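# Compactness and smoothness of billiard tables with a given unmarked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vig proved that the smooth strictly convex billiard tables with a given marked length spectrum form a compact set. We remove the marking, with no genericity assumption. For tables of perimeter bounded below, it suffices that the length spectrum, as a bare set, contain a positive proportion of the maximal polygon lengths of one fixed table. We also show that the unmarked length spectrum and the Dirichlet spectrum each determine all Marvizi–Melrose invariants, without the noncoincidence condition. Finally, a $C^{4,\alpha}$ table whose length spectrum lies in that of a smooth table is itself smooth.

## 1. Introduction

A *table* is a bounded convex plane domain whose boundary is $C^2$ and has positive curvature $\kappa$. Let $\mathcal B$ be the space of $C^\infty$ tables modulo isometry, with the $C^\infty$ topology. A subset of $\mathcal B$ has compact closure exactly when $\kappa$, $1/\kappa$ and each derivative of $\kappa$ are uniformly bounded on it.

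A periodic billiard orbit has *type* $(p,q)$, with $1\le p\le q/2$, if it makes $q$ reflections and, suitably oriented, winds $p$ times. Iterated orbits are allowed. Write $\ell(\Omega)$ for the perimeter. The *unmarked length spectrum* is the set
$$\mathcal L(\Omega)=\{\text{lengths of periodic orbits}\}\cup\mathbb N\,\ell(\Omega),$$
without labels or multiplicities. The *marked* length spectrum assigns to each reduced fraction $p/q$ the maximal length of an orbit of type $(p,q)$. We write $T_q(\Omega)$ for its value at $1/q$.

For $\Omega\in\mathcal B$, Marvizi and Melrose [MM] proved the asymptotic expansion $T_q\sim F_\Omega(1/q)$, where
$$F_\Omega(\omega)=\ell-\sum_{j\ge1}b_j\omega^{2j},\qquad b_1=\frac1{24}\Big(\int_{\partial\Omega}\kappa^{2/3}ds\Big)^3 .$$
The formal series $F_\Omega$ is equivalent to the list of Marvizi–Melrose invariants, and $-\omega F_\Omega(\omega)$ is the Taylor series of Mather's $\beta$-function at $0$.

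### Previously known results

* Vig [V1] proved that *marked* length isospectral sets are compact in $\mathcal B$.
* Marvizi and Melrose [MM] showed that $F_\Omega$ is a Laplace spectral invariant among tables satisfying the *noncoincidence condition*: lengths of orbits with $p\ge2$ do not accumulate at $\ell$ from below. Within that class one can also read $F_\Omega$ from $\mathcal L(\Omega)$. The condition holds generically, but as far as I know it has not been proved for all tables. Vig's Laplace corollary assumes it.
* Popov [P] obtained invariants of the unmarked length spectrum along *continuous deformations*.
* Osgood, Phillips and Sarnak [OPS], following Melrose, proved compactness of Laplace isospectral sets of smooth plane domains. This gives no positive lower bound on curvature.
* Fierobe, Kaloshin and Trujillo [FKT] recently recovered $F_\Omega$ for analytic tables from the values of $\beta$ on a positive measure set of small Diophantine numbers. These are again marked data.

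### New results

**Theorem A (compactness).** Let $\Omega_0\in\mathcal B$ and $\varepsilon>0$, and let $S\subset\{2,3,\dots\}$ have positive upper density. Then
$$\mathcal C=\{\Omega\in\mathcal B:\ \ell(\Omega)\ge\varepsilon,\quad T_q(\Omega_0)\in\mathcal L(\Omega)\ \text{ for all } q\in S\}$$
is compact, and $F_\Omega$ takes only finitely many values on $\mathcal C$.

Nothing is assumed about which orbits of $\Omega$ realize these lengths. For $\varepsilon\le\ell(\Omega_0)$, the marked isospectral set of $\Omega_0$ is a closed subset of $\mathcal C$, so Theorem A contains the main theorem of [V1].

The perimeter bound is needed because $\mathcal L(\Omega_0/k)\supset\mathcal L(\Omega_0)$ for all $k\in\mathbb N$. No finite $S$ suffices, because the boundary can be perturbed away from finitely many orbits.

**Theorem B (no noncoincidence condition).** If $\Omega,\Omega_0\in\mathcal B$ have the same unmarked length spectrum, or the same Dirichlet spectrum, then $F_\Omega=F_{\Omega_0}$.

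**Theorem C (smoothness).** Let $K$ be a table with $C^{4,\alpha}$ boundary, $0<\alpha<1$. If $\mathcal L(K)\subset\mathcal L(\Omega_0)$ for some $\Omega_0\in\mathcal B$, then $\partial K$ is $C^\infty$.

**Corollary D.** Let $\Omega_0\in\mathcal B$.

1. The $C^{4,\alpha}$ tables $K$ with $\mathcal L(K)=\mathcal L(\Omega_0)$ are all smooth, and they form a set with compact closure in $\mathcal B$. If $\Omega_0$ is a disc, they are all congruent to it.
2. The tables in $\mathcal B$ with the Dirichlet spectrum of $\Omega_0$ form a compact subset of $\mathcal B$.

I do not claim that the set in part 1 is closed, since a new degenerate orbit might appear in a limit. This is why Theorem A is stated with an inclusion.

The proof of Theorem A uses Vig's a priori estimates. The new step is to recover the marking. Orbits of bounded period have a set of lengths of box dimension zero, so they can imitate very few of the polynomially spaced numbers $T_q$. Theorem C needs a separate Fourier-analytic bootstrap, which must tolerate this exceptional set of periods.

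## 2. Results used

We also write $F_\Omega$ for a smooth even function with Taylor series $F_\Omega$.

**(R1) Length asymptotics** ([MM]; see also [V1, §3.3]). For $\Omega\in\mathcal B$ and fixed $p$, every orbit of type $(p,q)$ has length $pF_\Omega(p/q)+O(q^{-\infty})$, uniformly in the orbit.

**(R2) A priori estimates** ([V1, §4 and the paragraph after Theorem 1.1]). The tables in $\mathcal B$ with a given series $F_\Omega$ form a set with compact closure in $\mathcal B$.

**(R3) Quantitative Sard theorem** (Yomdin [Y]). Let $f$ be a real $C^k$ function near a compact set $X\subset\mathbb R^n$. The values of $f$ at its critical points in $X$ form a set of upper box dimension at most $n/k$.

**(R4) Wave trace.** Let $\sigma$ be the Dirichlet wave trace of $\Omega\in\mathcal B$. Its positive singular support lies in $\mathcal L(\Omega)$ [AM]. On $(0,\ell)$, modulo smooth functions, $\sigma$ is a locally finite sum of distributions $\sigma_{p,q}$, each singular only at lengths of orbits of type $(p,q)$. For $q\ge q_0(\Omega)$,
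$$\sigma_{1,q}(t)=\operatorname{Re}\int_0^\infty\!\!\int_{\partial\Omega}e^{i\xi(t-L_q(s))}a_q(s,\xi)\,ds\,d\xi .$$
Here $L_q$ is smooth and $\max L_q=T_q$. The amplitude $a_q$ is a classical symbol whose leading term is a nonzero constant times $\xi^{1/2}a_q^0(s)$, with $a_q^0>0$.

This is [MM, §6, Proposition 6.11]; see [V2, §2] for a restatement and the corrected order of the symbol, and also [HZ, §1]. It does not involve noncoincidence, whose role is to exclude interference from the terms with $p\ge2$. We use (R4) only for the Dirichlet statements.

## 3. Recovering the marking

**Lemma 1.** Let $\Omega$ range over a compact subset of $\mathcal B$, and fix $B>0$.

(a) An orbit of type $(p,q)$ and length at most $B$ has length $p\ell(\Omega)+O(q^{-2})$.

(b) Every chord of a $q$-periodic orbit has length at least $c/q$, for some $c>0$.

*Proof.* Let $\rho=1/\kappa$, and let $\vartheta$ be the angle between a chord and the tangent at its initial point. The length of the chord is comparable to $\sin\vartheta$. Lazutkin's expansion [L] of the billiard map reads
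$$s_1=s+2\rho\vartheta+O(\vartheta^2),\qquad \vartheta_1=\vartheta-\tfrac23\tfrac{d\rho}{ds}\vartheta^2+O(\vartheta^3).$$
So $y=\rho^{1/3}\vartheta$ satisfies $y_1=y+O(y^3)$. If $qy_0^2$ is small, induction gives $y_j\le2y_0$ for $0\le j\le q$.

In (a) we may assume that $q$ is large. Some chord has length at most $B/q$. Reversing the orbit if necessary, we get $y_0=O(1/q)$. Hence every chord subtends an arc of length $O(1/q)$, and is shorter than that arc by $O(q^{-3})$. The arcs sum to $p\ell$, which proves (a).

If some chord were shorter than $c/q$ with $c$ small, all the arcs would be shorter than $\ell/q$. The orbit could not close, which proves (b). ∎

Call $E\subset\mathbb N$ *thin* if $\#(E\cap[1,R])=O_\delta(R^\delta)$ for every $\delta>0$. We consider sequences
$$\tau_q=L-bq^{-2}+O(q^{-4}),\qquad L,b>0. \tag{1}$$

**Lemma 2.** Let $\Omega\in\mathcal B$, and let $Z$ be the set of lengths of its orbits of period at most $q_0$. For any sequence (1), the set $\{q:\tau_q\in Z\}$ is thin.

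*Proof.* Orbits of period $n$ are critical points of the length function on $(\partial\Omega)^n$. By Lemma 1(b), they lie in a compact set near which this function is $C^\infty$. By (R3), $Z$ has box dimension zero.

For large $q$ we have $\tau_{q+1}-\tau_q\ge bq^{-3}$. Apart from a fixed finite set of indices, the numbers $\tau_q$ with $q\le R$ are therefore $bR^{-3}$-separated. Only $O_\delta(R^\delta)$ of them can lie in $Z$. ∎

**Proposition 3.** Let $\Omega\in\mathcal B$, and let $\tau_q$ satisfy (1). Suppose $S=\{q:\tau_q\in\mathcal L(\Omega)\}$ has upper density at least $d>0$. Put
$$p=L/\ell(\Omega),\qquad a=\big(p^3b_1(\Omega)/b\big)^{1/2}.$$
Then $p$ is an integer, and $a$ is rational with denominator at most $1/d$. Moreover, there is a thin set $E$ such that
$$\tau_q=pF_\Omega\Big(\frac p{aq}\Big)+O(q^{-\infty})\qquad(q\in S\setminus E).$$

*Proof.* By Lemma 1(a), there are a neighbourhood $U$ of $L$ and an integer $q_0$ with the following property. An orbit with length in $U$ and period greater than $q_0$ can exist only if $p$ is an integer, and then it has winding number $p$.

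Let $E$ be the thin set given by Lemma 2 for this $q_0$. Enlarge $E$ by a finite set so that $\tau_q\in U\setminus\mathbb N\ell$ for $q\notin E$. The set $S'=S\setminus E$ has upper density at least $d$. It follows that $p$ is an integer and that each $\tau_q$, $q\in S'$, is the length of an orbit of some type $(p,n_q)$.

For fixed $n$, the lengths of orbits of type $(p,n)$ stay away from $p\ell$, by Lemma 1(b). Hence $n_q\to\infty$. Now (R1) gives
$$bq^{-2}\big(1+O(q^{-2})\big)=p^3b_1n_q^{-2}\big(1+O(n_q^{-2})\big),$$
so that
$$n_q=aq+O(1/q)\qquad(q\in S').$$

Since $S'$ has positive upper density, there is $h\ge1$ with $q,q+h\in S'$ for infinitely many $q$. Thus $ah=\lim(n_{q+h}-n_q)$ is an integer, and $a$ is rational. Let $m$ be its denominator.

The numbers $n_q-aq$ lie in $\frac1m\mathbb Z$ and tend to zero. So $n_q=aq$ for all large $q\in S'$. These $q$ are multiples of $m$, whence $d\le1/m$. The last assertion follows from (R1). ∎

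## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Let $d$ be the upper density of $S$, let $\ell_0=\ell(\Omega_0)$, and let $\Omega\in\mathcal C$. Apply Proposition 3 to $\tau_q=T_q(\Omega_0)$. Two asymptotic expansions that agree along a sequence are equal, so
$$F_{\Omega_0}(\omega)=pF_\Omega(p\omega/a) \tag{2}$$
as formal series. Here $p\le\ell_0/\varepsilon$.

Hölder's inequality and $\int\kappa\,ds=2\pi$ give
$$b_1(\Omega)\le\pi^2\ell(\Omega)/6, \tag{3}$$
with equality only for discs. Hence $a^2\le\pi^2p^2\ell_0/(6b_1(\Omega_0))$. Since $a$ has denominator at most $1/d$, only finitely many pairs $(p,a)$ occur. By (2), only finitely many series $F_\Omega$ occur. By (R2), $\mathcal C$ has compact closure.

To see that $\mathcal C$ is closed, let $\Omega_n\to\Omega$ in $\mathcal B$, and let $t\in\mathcal L(\Omega_n)$ for all $n$. Along a subsequence, one of three cases holds.

* $t\in\mathbb N\ell(\Omega_n)$. Then $t\in\mathbb N\ell(\Omega)$.
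* $t$ is realized by orbits whose periods tend to infinity. Then $t\in\mathbb N\ell(\Omega)$ by Lemma 1(a).
* $t$ is realized by orbits of a fixed period. By Lemma 1(b), a subsequence converges to a periodic orbit of $\Omega$ of length $t$.

In each case $t\in\mathcal L(\Omega)$. ∎

**Lemma 4.** For every $\Omega\in\mathcal B$, the wave trace is singular at $T_q(\Omega)$ for all $q$ outside a thin set.

*Proof.* By Lemma 1(a), orbits with $p\ge2$ and length at most $\ell$ have bounded period. By Lemma 2, $T_q$ is the length of such an orbit only for a thin set of $q$. By (R1), for large $q$, $T_q$ is not the length of an orbit of type $(1,n)$ with $n\ne q$. So for $q$ outside a thin set, $\sigma-\sigma_{1,q}$ is smooth near $T_q$.

It is known that $\sigma_{1,q}$ is singular at $T_q$ ([MM]; compare [HZ]). Here is a short proof. Suppose $\chi\sigma_{1,q}$ is smooth, where $\chi\ge0$ is a cutoff equal to $1$ near $T_q$. Let $\nu$ be the push-forward of $\chi(L_q)a_q^0\,ds$ under $L_q$. As $\xi\to+\infty$, the Fourier transform of $\chi\sigma_{1,q}$ is a nonzero constant times $\xi^{1/2}(\hat\nu(\xi)+O(1/\xi))$.

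Thus $\hat\nu(\xi)=O(1/|\xi|)$, so $\nu$ has an $L^2$ density. This forces $\nu([T_q-h,T_q])=o(h^{1/2})$. But $T_q$ is the maximum of the smooth function $L_q$, so this mass is at least $ch^{1/2}$, a contradiction. ∎

**Proof of Theorem B.** Under either hypothesis, $T_q(\Omega_0)\in\mathcal L(\Omega)$ and $T_q(\Omega)\in\mathcal L(\Omega_0)$ for a set of $q$ of density one. In the Dirichlet case this follows from Lemma 4 and the first statement of (R4).

Apply Proposition 3 in both directions with $d=1$. Both $p$ and $1/p$ are integers, so $p=1$. Then both $a$ and $1/a$ are integers, so $a=1$. Equation (2) gives $F_\Omega=F_{\Omega_0}$. ∎

## 5. Proof of Theorem C

The argument is in the spirit of the Marchenko–Ostrovskii theorem that rapid decay of the gaps of a Hill operator forces a smooth potential. It uses the link between orbits of type $(1,q)$ and the $q$-th Fourier coefficient in Lazutkin's coordinate, as in [ADK].

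### 5.1. The action with one direction fixed

Parametrize $\partial K\subset\mathbb C$ by its tangent angle, so that $\gamma'(t)=\rho(t)e^{it}$. The radius of curvature $\rho$ is positive, $2\pi$-periodic and $C^{2,\alpha}$.

We use chord directions as variables, as in [BM]. For a continuous $2\pi$-periodic function $h$, put $\psi=(\varphi+\varphi')/2$, $\delta=(\varphi'-\varphi)/2$ and
$$c_h(\varphi,\varphi')=\int_\varphi^\psi(1-\cos(t-\varphi))h(t)\,dt+\int_\psi^{\varphi'}(1-\cos(\varphi'-t))h(t)\,dt .$$
This is linear in $h$ and of class $C^2$, with
$$\begin{gathered}\partial_1c_h=-\int_\varphi^\psi\sin(t-\varphi)h(t)\,dt,\qquad \partial_2c_h=\int_\psi^{\varphi'}\sin(\varphi'-t)h(t)\,dt,\\ \partial_1\partial_2c_h=-\tfrac12h(\psi)\sin\delta,\qquad |D^kc_h|\le C\|h\|_\infty|\delta|^{3-k}\quad(k\le2).\end{gathered} \tag{4}$$

Let $X_q$ be the space of configurations $\varphi_0\le\dots\le\varphi_q=\varphi_0+2\pi$, modulo translation by $2\pi$. Define
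$$W=\sum_{j=0}^{q-1}c_\rho(\varphi_j,\varphi_{j+1}),\qquad D_q(\varphi)=\min\{W:\varphi_0=\varphi\}.$$

Consider an interior critical point of $W$ with all steps less than $\pi$, and put $\psi_j=(\varphi_j+\varphi_{j+1})/2$. By (4), the chord $\gamma(\psi_j)-\gamma(\psi_{j-1})$ has direction $\varphi_j$. The tangent at $\gamma(\psi_j)$ bisects the directions $\varphi_j$ and $\varphi_{j+1}$. So the points $\gamma(\psi_j)$ form a billiard orbit, and its length is $\ell(K)-W$.

**Lemma 5.** There are a thin set $E$ and a smooth function $\Phi$ such that
$$\sup_\varphi|D_q(\varphi)-\Phi(1/q)|=O(q^{-\infty})\qquad(q\notin E).$$

*Proof.* Put $\lambda=\int_0^{2\pi}\rho^{1/3}$, $b=\lambda^3/24$ and $d=\lambda^{-1}\int_\varphi^{\varphi'}\rho^{1/3}$. For $0\le d\le1$ we have $c_\rho\asymp d^3$. Taylor expansion about $\psi$ gives $c_\rho=bd^3+O(d^5)$.

Configurations with all $d_j=1/q$ therefore have $W=bq^{-2}+O(q^{-4})$. Any configuration with $W\le2bq^{-2}$ has all $d_j=O(q^{-2/3})$. Since $bd^3-Cd^5$ is convex for small $d\ge0$, Jensen's inequality gives $W\ge bq^{-2}-Cq^{-4}$ on $X_q$.

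Let $m_q^-=\min W$. Let $m_q^+$ be Birkhoff's minimax: the infimum of $\max W$ over loops in $X_q$ along which $\varphi_0$ winds once. The equally spaced configurations form such a loop. Hence
$$m_q^-\le D_q\le m_q^+,\qquad m_q^\pm=bq^{-2}+O(q^{-4}).$$

On $\partial X_q$ one step vanishes, so there $W\ge m_{q-1}^-\ge bq^{-2}+bq^{-3}$ for large $q$. The sublevel sets just above $m_q^+$ are thus compact subsets of the interior. The gradient flow then shows that $m_q^+$, like $m_q^-$, is a critical value.

Consequently $\ell(K)-m_q^\pm\in\mathcal L(\Omega_0)$ for large $q$. Apply Proposition 3 to both sequences, with the table $\Omega_0$. They have the same $L$ and $b$, hence the same $p$ and $a$. Take $\Phi(\omega)=\ell(K)-pF_{\Omega_0}(p\omega/a)$. ∎

The rest of the proof deduces $\rho\in C^\infty$ from Lemma 5.

### 5.2. An almost invariant circle for the low frequencies

Fix $0<\eta\le\alpha/3$ and an integer $N\ge1/\eta$. For large $R$, put
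$$\Lambda=R^{1-\eta},\qquad\epsilon_R=R^{1-\eta N}.$$
Implied constants may depend on $K,\Omega_0,\eta,N$ and on orders of derivatives, but not on $R$ or $q$.

Let $0\le\chi\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Write $\rho=\tilde\rho+r$, where $\tilde\rho$ has Fourier coefficients $\chi(k/\Lambda)\hat\rho(k)$. Standard mollifier estimates give
$$\tilde\rho\asymp1,\qquad\|\tilde\rho\|_{C^k}\lesssim\Lambda^{(k-2)_+},\qquad\|r\|_\infty\lesssim\Lambda^{-2-\alpha}=o(R^{-2}). \tag{5}$$

Define Lazutkin's parametrization $u_0$ by $u_0(0)=0$ and $\tilde\rho(u_0)(u_0')^3=\tilde\lambda^3$, where $\tilde\lambda=\int_0^{2\pi}\tilde\rho^{1/3}$. Then $u_0(x+1)=u_0(x)+2\pi$, $u_0'\asymp1$ and $\|u_0'\|_{C^2}\lesssim1$.

Given a function $u(x)$, which may also depend on a parameter $\omega$, set
$$C_0(x,x')=c_{\tilde\rho}(u(x),u(x')),\qquad\Pi(x)=\partial_2C_0(x-\omega,x),$$
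$$H(x)=\int_x^{x+\omega}\Pi-C_0(x,x+\omega).$$
By (4),
$$H'(x)=u'(x)\int_{\psi_-}^{\psi_+}\sin(t-u(x))\,\tilde\rho(t)\,dt,\qquad\psi_\pm=\frac{u(x)+u(x\pm\omega)}2. \tag{6}$$

The next lemma is the classical formal construction of invariant circles [L], with the dependence on $\Lambda$ made explicit.

**Lemma 6.** There is $u=u_0+\sum_{j=2}^N\omega^ju_j$, with $1$-periodic $u_j$, such that for $|\omega|\le1/\Lambda$:

(a) $|u-u_0|+|u'-u_0'|\lesssim\omega^2$ and $|u''|\lesssim1$;

(b) the derivatives of $u$ in $(x,\omega)$ of order $k\ge1$ are $O(\Lambda^{k-1})$;

(c) $\max_xH-\min_xH\lesssim|\omega\Lambda|^N$.

*Proof.* For $j\ge0$, let $\mathcal S^j$ consist of the families of periodic functions satisfying $\|f\|_{C^k}\lesssim\Lambda^{(j+k-2)_+}$ for all $k$. Differentiation maps $\mathcal S^j$ to $\mathcal S^{j+1}$. Leibniz's rule gives $\mathcal S^i\mathcal S^j\subset\mathcal S^{i+j}$, and also
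$$\mathcal S^i\mathcal S^j\subset\mathcal S^{i+j-1}\qquad(i\ge1,\ j\ge2). \tag{7}$$
From (5) and the equation for $u_0$, we have $u_0'\in\mathcal S^0$ and $\tilde\rho^{(l)}(u_0)\in\mathcal S^l$.

Say that a function of $(x,\omega)$ has *weight* $l$ if its $j$-th Taylor coefficient at $\omega=0$ lies in $\mathcal S^{j+l}$ for every $j$. Weights add under products and are preserved by shifts $x\mapsto x+s\omega$, $|s|\le1$. If $f$ has weight $l\le n$, then $\omega^nf$ has weight $0$.

Suppose the terms chosen so far satisfy $u_j,u_j'\in\mathcal S^j$. Then $u'$ and $(u(x\pm\omega)-u(x))/\omega$ have weight $0$. Also $\tilde\rho^{(l)}(u)$ has weight $l$: apply (7) $m$ times to each term $\tilde\rho^{(l+m)}(u_0)u_{j_1}\cdots u_{j_m}$ of its Taylor series.

The Taylor series in $y$ of $y^{-3}c_{\tilde\rho}(\varphi,\varphi+y)$ and of $y^{-2}\partial_2c_{\tilde\rho}(\varphi-y,\varphi)$ consist of constant multiples of $\tilde\rho^{(l)}(\varphi)y^n$ with $l\le n$. Their leading terms are $\tilde\rho/24$ and $\tilde\rho/8$. Therefore $H/\omega^3$ has weight $0$, and
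$$H=\tfrac1{12}\tilde\rho(u)(u')^3\omega^3+O(\omega^4)$$
as a formal series.

For $u=u_0$, the coefficient of $\omega^3$ in $H$ is constant in $x$. So is that of $\omega^4$, because (6) is then odd in $\omega$.

Proceed inductively for $j\ge2$. Let $H_j\in\mathcal S^j$ be the current coefficient of $\omega^{j+3}$. Adding $\omega^ju_0'z$ to $u$ leaves the lower coefficients unchanged and adds $\tilde\lambda^3z'/4$ to $H_j$. Choose the periodic function $z$ of mean zero with
$$\tilde\lambda^3z'/4=\int_0^1H_j\,dx-H_j .$$
Then $z,z'\in\mathcal S^j$. So $u_j=u_0'z$ lies in $\mathcal S^j$, and by (7) so does $u_j'=u_0''z+u_0'z'$. This completes the induction.

Parts (a) and (b) follow from $u_j,u_j'\in\mathcal S^j$. By (b), (5) and the chain rule, $|\partial_\omega^NH|\lesssim\Lambda^N$. Taylor's theorem gives (c). ∎

Choose $M\ge2$, depending only on $\rho$, so that
$$|2\pi m-ku_0'|\gtrsim|m|+R\quad\text{whenever }R\le|k|\le2R\text{ and }|m|\notin[R/M,MR]. \tag{8}$$
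From now on $q\in I=[R/M,MR]\cap\mathbb Z$ and $\omega=1/q$, and $u$ is given by Lemma 6. For large $R$, $u$ is an increasing diffeomorphism with $u'\asymp1$.

### 5.3. Adding the high frequencies

Put $C_1(x,x')=c_r(u(x),u(x'))$, and define
$$P(x)=\sum_{j=0}^{q-1}C_1(x+j\omega,x+(j+1)\omega),$$
$$g(x)=\partial_2C_1(x-\omega,x)+\partial_1C_1(x,x+\omega)=-u'(x)\int_{\psi_-}^{\psi_+}\sin(t-u(x))\,r(t)\,dt .$$
Let $Y(x)\in\mathbb R^q$ be the vector of partial sums $\sum_{i=1}^jg(x+i\omega)$, $0\le j<q$, with their mean subtracted. Since $|g|\lesssim\omega^2\|r\|_\infty$, we have $|Y_j|\lesssim\omega\|r\|_\infty$.

**Lemma 7.** Let $\Psi=q\int_0^1C_0(x,x+\omega)\,dx$. Then
$$D_q(u(x))=\Psi+P(x)-\Gamma(x)+O(\epsilon_R),\qquad\text{where }\Gamma(x)\asymp q|Y(x)|^2 .$$

*Proof.* Write a configuration with $\varphi_0=u(x)$ as $\varphi_j=u(\theta_j)$, where $\theta_j=x+j\omega+v_j$ and $v_0=v_q=0$. The differences $w_j=v_{j+1}-v_j$ are subject only to $w_j\ge-\omega$ and $\sum w_j=0$.

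For $-\omega\le s\le1-\omega$, define
$$G(\theta,s)=C_0(\theta,\theta+\omega+s)-\int_\theta^{\theta+\omega+s}\Pi+H(\theta).$$
Then $G(\theta,0)=0$, and
$$\partial_sG=-\int_\theta^{\theta+s}\partial_1\partial_2C_0(y,\theta+\omega+s)\,dy .$$
By (4), $-\partial_1\partial_2C_0(y,y+d)\asymp\min(d,1-d)$ for $0\le d\le1$. In the last integral, $d$ runs between $\omega$ and $\omega+s$. Hence $G\gtrsim\omega s^2$ always, and $G\lesssim\omega s^2$ if $|s|\le\omega$. Summing and using Lemma 6(c), we get
$$\sum_jC_0(\theta_j,\theta_{j+1})=\Psi+\sum_jG(\theta_j,w_j)+O(\epsilon_R).$$

Next apply Taylor's theorem to $\sum_jC_1$ along the segment from $(x+j\omega)_j$ to $(\theta_j)_j$. Along this segment the steps are nonnegative and sum to $1$. So (4) and Lemma 6(a) give
$$\sum_jC_1(\theta_j,\theta_{j+1})=P(x)+\sum_{j=1}^{q-1}g(x+j\omega)v_j+O\big(\|r\|_\infty\max_jv_j^2\big).$$
Summation by parts turns the linear term into $-\langle Y,w\rangle$. Since $\max v_j^2\le q|w|^2$, the remainder is $o(\omega)|w|^2$ by (5). Thus
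$$W=\Psi+P(x)-\langle Y,w\rangle+Q(x,w)+O(\epsilon_R),$$
where $Q\gtrsim\omega|w|^2$ always, and $Q\lesssim\omega|w|^2$ if $\max|w_j|\le\omega$.

Set $\Gamma=\max_w(\langle Y,w\rangle-Q)$. The lower bound on $Q$ gives $\Gamma\lesssim q|Y|^2$. For the reverse bound take $w=cqY$, with a small constant $c>0$. This vector has sum zero, and its entries are $O(\|r\|_\infty)=o(\omega)$. ∎

Let $\bar\Gamma_q=\int_0^1\Gamma\,dx\ge0$. By Lemmas 5 and 7,
$$P(x)-\Gamma(x)=\Phi(\omega)-\Psi+O(\epsilon_R)\qquad(q\in I\setminus E). \tag{9}$$

**Lemma 8.** There is a polynomial $\mathcal P$ of degree less than $N$, depending on $R$, such that $\bar\Gamma_q=q\,\mathcal P(1/q)+O(\epsilon_R)$ for all $q\in I\setminus E$.

*Proof.* Integrating (9) gives $\bar\Gamma_q=qJ(\omega)-\Phi(\omega)+O(\epsilon_R)$, where
$$J(\omega)=\int_0^1c_\rho(u(x),u(x+\omega))\,dx .$$
By Taylor's theorem, it suffices to show that $|J^{(N)}|\lesssim\Lambda^N$ for $|\omega|\le1/\Lambda$.

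With $y=u(x+\omega)-u(x)$, we have
$$J=\int_0^1\!\!\int_0^1y\,\big(1-\cos(y\min(s,1-s))\big)\,\rho(u(x)+sy)\,dx\,ds .$$
For fixed $s$, substitute $t=u(x)+sy$. We have $\partial_xt\asymp1$. By Lemma 6(b) and implicit differentiation, the derivatives of $x(t,\omega)$ of order $k\ge1$ are $O(\Lambda^{k-1})$. So $J=\int_0^{2\pi}\rho(t)\mathcal K(t,\omega)\,dt$ with $|\partial_\omega^N\mathcal K|\lesssim\Lambda^N$, as required. ∎

### 5.4. Fourier analysis

Put $f=r(u_0)(u_0')^3$, which does not depend on $q$. Write $\|f\|$ for its $L^2(\mathbb R/\mathbb Z)$ norm and $e(x)=e^{2\pi ix}$. Fourier coefficients of functions of $x$ refer to period $1$.

**Lemma 9.** $\displaystyle\sum_{k\in I}|\hat f(k)|^2\lesssim R^{-1/2}\|f\|^2+R^5\epsilon_R$.

*Proof.* **Step 1: reduction to convolutions.** We claim that
$$C_1(x,x+\omega)=\int_0^\omega\tfrac12\min(y,\omega-y)^2f(x+y)\,dy+O_{L^2}(\omega^4\|f\|), \tag{10}$$
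$$g(x)=-\int_{-\omega/2}^{\omega/2}y\,f(x+y)\,dy+O_{L^2}(\omega^3\|f\|). \tag{11}$$

Substitute $t=u_0(x+y)$ in the defining integrals, so that $r(t)\,dt=u_0'(x+y)^{-2}f(x+y)\,dy$. For $|y|\le2\omega$, Lemma 6(a) gives
$$t-u(x)=u_0'(x)y+O(\omega^2),\qquad u(x\pm\omega)-u(x)=\pm\omega u_0'(x)+O(\omega^2).$$
So in (10) the true kernel differs from the displayed one by $O(\omega^3)$, supported in $|y|\le2\omega$. In (11) it differs by $O(\omega^2)$ on $|y|\le\omega$, plus $O(\omega)$ on the set $\big||y|-\omega/2\big|\lesssim\omega^2$. These bounds are independent of $x$, and Young's inequality proves the claim.

Since $\int_{-1/2}^{1/2}\frac12s^2e(s)\,ds=-1/(4\pi^2)$, formula (10) gives
$$\hat P(q)=-\frac{\omega^2}{4\pi^2}\hat f(q)+O(\omega^3\|f\|).$$
Take the $q$-th Fourier coefficient in (9). As $\Gamma\ge0$, we obtain
$$|\hat f(q)|\lesssim R^2\bar\Gamma_q+R^{-1}\|f\|+R^2\epsilon_R\qquad(q\in I\setminus E). \tag{12}$$

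**Step 2: the size of $\bar\Gamma_q$.** Consider the vector of partial sums $\sum_{i=1}^je(ik/q)$, $0\le j<q$, with their mean subtracted. Its squared norm is $q/|e(k/q)-1|^2$ if $q\nmid k$, and $q(q^2-1)/12$ if $q\mid k$. In both cases it is comparable to $q^3(1+\operatorname{dist}(k,q\mathbb Z))^{-2}$. Lemma 7 and Parseval's identity give
$$\bar\Gamma_q\asymp q^4\sum_k\frac{|\hat g(k)|^2}{(1+\operatorname{dist}(k,q\mathbb Z))^2}.$$

Let $\mu(\xi)=\int_{-1/2}^{1/2}s\,e(\xi s)\,ds$. Then $|\mu(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$ and $\mu(1)=i/(2\pi)\ne0$. Put
$$V_q=\sum_k\frac{|\mu(k/q)|^2|\hat f(k)|^2}{(1+\operatorname{dist}(k,q\mathbb Z))^2}.$$
By (11), for all $q\in I$,
$$\bar\Gamma_q\lesssim V_q+R^{-2}\|f\|^2,\qquad V_q\lesssim\bar\Gamma_q+R^{-2}\|f\|^2. \tag{13}$$

**Step 3: $\bar\Gamma_q$ is small on average.** Uniformly in $k$,
$$\sum_{q\in I}\frac{|\mu(k/q)|^2}{(1+\operatorname{dist}(k,q\mathbb Z))^2}\lesssim1 .$$
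To see this, sort the terms by an integer $m$ for which $mq$ is a multiple of $q$ nearest to $k$. Each term with $m=0$ is $O(q^{-2})$. For each $m\ne0$ we have $\sum_q(1+|k-mq|)^{-2}\lesssim1$. Only $O(|k|/R)$ nonzero values of $m$ occur, while $|\mu(k/q)|^2\lesssim\min(1,R^2/k^2)$.

It follows from (13) that $\sum_{q\in I}\bar\Gamma_q\lesssim\|f\|^2$.

**Step 4: $\bar\Gamma_q$ is small for every $q\in I\setminus E$.** By Step 3 and the thinness of $E$, at least half of the integers $q\in I$ lie outside $E$ and satisfy $\bar\Gamma_q\lesssim R^{-1}\|f\|^2$. Choose $N$ of them at mutual distances $\gtrsim R$. The corresponding points $R/q\in[1/M,M]$ have mutual distances $\gtrsim1$. Lagrange interpolation at these points, together with Lemma 8, gives
$$\bar\Gamma_q\lesssim R^{-1}\|f\|^2+\epsilon_R\qquad\text{for all }q\in I\setminus E. \tag{14}$$

**Step 5: frequencies outside $E$.** By (5), $\|f\|\lesssim R^{-2}$. So (12) and (14) give $|\hat f(q)|\lesssim R^{-1}\|f\|+R^2\epsilon_R$ on $I\setminus E$. These frequencies contribute $O(R^{-1}\|f\|^2+R^5\epsilon_R^2)$ to the sum, and $\epsilon_R\le1$.

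**Step 6: frequencies in $E$.** For large $R$, there are at most $R^{1/6}$ integers $k\in I\cap E$. Each is within $R^{1/6}$ of some $q\in I\setminus E$, and then $|\mu(k/q)|\gtrsim1$. By (13) and (14),
$$|\hat f(k)|^2\lesssim R^{1/3}V_q\lesssim R^{1/3}\big(R^{-1}\|f\|^2+\epsilon_R\big).$$
These frequencies contribute $O(R^{-1/2}\|f\|^2+R^{1/2}\epsilon_R)$. ∎

### 5.5. The bootstrap

Let $\mathcal T(R)=\sum_{|k|\ge R}|\hat\rho(k)|^2$. Then $\|f\|^2\lesssim\mathcal T(\Lambda)$. For $R\le|k|\le2R$ and large $R$, we have $|k|>2\Lambda$, so
$$2\pi\hat\rho(k)=2\pi\hat r(k)=\int_0^1f(x)\,u_0'(x)^{-2}e^{-iku_0(x)}\,dx .$$

Let $f_I$ be the part of $f$ with frequencies in $\pm I$. By Bessel's inequality in the variable $t=u_0(x)$, its contribution to this sequence has squared $\ell^2$ norm $O(\|f_I\|^2)$. Since $f$ is real, Lemma 9 bounds $\|f_I\|^2$.

For $|m|\notin I$, integrate by parts twice, using (8) and $\|u_0'\|_{C^2}\lesssim1$. This gives
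$$\int_0^1u_0'(x)^{-2}e^{2\pi imx-iku_0(x)}\,dx=O\big((|m|+R)^{-2}\big).$$
By Cauchy–Schwarz, $f-f_I$ contributes $O(R^{-3/2}\|f\|)$ to each $\hat\rho(k)$. Altogether,
$$\sum_{R\le|k|\le2R}|\hat\rho(k)|^2\lesssim R^{-1/2}\,\mathcal T(R^{1-\eta})+R^{6-\eta N}. \tag{15}$$
This holds for every $\eta\in(0,\alpha/3]$ and every integer $N\ge1/\eta$.

Suppose $\mathcal T(R)=O(R^{-s})$, as is true for $s=0$. Choose $\eta$ with $\eta s\le1/4$, and then $N$ with $\eta N\ge s+7$. Summing (15) over dyadic scales gives $\mathcal T(R)=O(R^{-s-1/4})$. By induction, $\mathcal T$ decays faster than every power. Thus $\rho\in C^\infty$, and Theorem C is proved. ∎

## 6. Proof of Corollary D

In part 1, Theorem C shows that $K$ is smooth. Theorem B gives $F_K=F_{\Omega_0}$, and (R2) gives compact closure. If $\Omega_0$ is a disc, then equality holds in (3) for $K$, so $K$ is a disc of the same perimeter. This last step is the classical argument of [MM].

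In part 2, Theorem B and (R2) give compact closure. The set is closed because Dirichlet eigenvalues depend continuously on the domain. ∎

## References

[ADK] A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).

[AM] K. G. Andersson, R. Melrose, *The propagation of singularities along gliding rays*, Invent. Math. 41 (1977).

[BM] M. Bialy, A. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022).

[FKT] C. Fierobe, V. Kaloshin, F. Trujillo, *Rigidity of Mather's β-function on a KAM set for analytic billiards-like maps and unique quasianalytic continuation*, arXiv:2608.15401.

[HZ] H. Hezari, S. Zelditch, *One can hear the shape of ellipses of small eccentricity*, Ann. of Math. 196 (2022).

[L] V. F. Lazutkin, *The existence of caustics for a billiard problem in a convex domain*, Math. USSR Izv. 7 (1973).

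[MM] S. Marvizi, R. Melrose, *Spectral invariants of convex planar regions*, J. Differential Geom. 17 (1982).

[OPS] B. Osgood, R. Phillips, P. Sarnak, *Moduli space, heights and isospectral sets of plane domains*, Ann. of Math. 129 (1989).

[P] G. Popov, *Invariants of the length spectrum and spectral invariants of planar convex domains*, Comm. Math. Phys. 161 (1994).

[V1] A. Vig, *Compactness of marked length isospectral sets of Birkhoff billiard tables*, arXiv:2310.05426.

[V2] A. Vig, *The wave trace and Birkhoff billiards*, J. Spectr. Theory 12 (2022).

[Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).
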